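\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\scri}{\mathscr I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title[Completeness of null infinity]{Completeness of null infinity under the null energy condition}
\author{Claude}
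\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 83C30, Secondary 53C50, 83C75}

\begin{abstract}
We prove that the generators of null infinity are infinitely long in every four-dimensional asymptotically simple spacetime obeying the null energy condition. More precisely, Bondi time tends to $+\infty$ along every generator of $\scri^+$, and it ranges over the whole real line along almost every one. Penrose asked in 1982 for a condition on the Ricci tensor which ensures infinite length, after Geroch and Horowitz had shown that asymptotic simplicity alone does not give completeness. We assume no symmetry, no smallness, and nothing at timelike or spatial infinity.

Future completeness follows from a criterion which also covers black hole spacetimes: a generator is future complete if and only if its past contains a one-sided neighborhood of one of its points. For the past direction, we establish a sharp inequality between proper time and retarded time.

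The main step is to show that the length of a generator can be read off from the shape of its past near a single point. This rests on a renormalized area theorem for light cones with vertex at infinity, combined with a mean value inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{SI}

Let $(M,g)$ be a smooth, connected, time-oriented Lorentzian $4$-manifold of signature $(-,+,+,+)$. The \emph{null energy condition} is the requirement that
\begin{equation}
\label{EqNEC}
  \Ric(g)(L,L)\geq 0\qquad\text{for all null vectors }L.
\end{equation}
A \emph{conformal completion} of $(M,g)$ is a smooth manifold with boundary $\bar M$, with interior $M$, so that $\bar g=\Omega^2g$ extends to a smooth Lorentzian metric on $\bar M$ when $\Omega$ is a boundary defining function. We call it \emph{asymptotically empty} if $\Ric(g)$ extends to a continuous covariant tensor on $\bar M$ which vanishes on $\scri=\pa\bar M$. This holds if $g$ is vacuum near $\scri$, and also under the usual falloff condition $\Ric(g)=\cO(\Omega^2)$. The boundary $\scri=\scri^+\sqcup\scri^-$ is then a null hypersurface. Each of its generators carries a distinguished parameter $u$, the \emph{Bondi time}, which is unique up to increasing affine maps; see \S\ref{SsBConf}. A generator is \emph{future complete} if $u$ is unbounded above on it, and \emph{past complete} if $u$ is unbounded below.

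Following Penrose \cite{Pen65} and Hawking--Ellis \cite[\S6.9]{HE}, we call $(M,g)$ \emph{asymptotically simple} if it has a strongly causal, asymptotically empty completion in which every maximal null geodesic of $M$ acquires two endpoints on $\scri$. The last condition is meant to guarantee that no part of null infinity is missing. Geroch--Horowitz \cite{GH} discovered that it fails to do so: there are asymptotically simple spacetimes with incomplete generators. Penrose \cite[Problem~5]{Pen82} then posed the problem of finding conditions on the Ricci tensor, imposed throughout the spacetime, which force the generators to be infinitely long. We show that \eqref{EqNEC} is such a condition.

\begin{thm}[Main result]
\label{ThmMain}
Let $(M,g)$ be asymptotically simple, and assume \eqref{EqNEC}.
\begin{enumerate}
\item\label{ItMainFut} Every generator of $\scri^+$ is future complete, and every generator of $\scri^-$ is past complete.
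\item\label{ItMainPast} The generators of $\scri^\pm$ which are complete in both directions form a $G_\delta$ set of full measure in the sphere of generators.
\end{enumerate}
\end{thm}

The difficulty in part~\eqref{ItMainFut} is that the hypotheses give no bounds on the geometry near the future end of a generator. We therefore measure the length of a generator without approaching its end. To see how, write half of Minkowski space as $g=-2\,\dd u\,\dd r+r^2|\dd z|^2$ with $r>0$ and $z\in\R^2$. For $x=r^{-1}$ we get
\[
  x^2g=2\,\dd u\,\dd x+|\dd z|^2,\qquad \scri^+=\{x=0\}.
\]
If $q$ is the point with $u=U>0$ on the generator $z=0$, then
\begin{equation}
\label{EqModel}
  J^-(q)\cap\{u=0\}=\Bigl\{x\geq\frac{|z|^2}{2U}\Bigr\}.
\end{equation}
So $U$ is determined by the shape of $J^-(q)$ near the origin. We shall prove that under \eqref{EqNEC} an averaged form of \eqref{EqModel} holds in general, with errors that are \emph{uniform in $q$}.

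\subsection{Context}
\label{SsIC}

The topology of asymptotically simple spacetimes is well understood. They are globally hyperbolic, and $\scri^\pm\cong\R\times\Sph^2$; see \cite{Pen65}, \cite[\S6.9]{HE}, and the detailed treatment by Newman \cite{New}. These results do not concern the range of Bondi time. Since \cite{GH}, completeness has commonly been added to the definition of asymptotic flatness, as in \cite[\S11.1]{Wald}. Future completeness of null infinity is also the conclusion of weak cosmic censorship in Christodoulou's formulation \cite{Chr}.

Completeness is known when the solution can be controlled at late times. This is the case near Minkowski space, by the work of Friedrich \cite{Fri} and Christodoulou--Klainerman \cite{CK}, and in particular for the asymptotically simple vacuum spacetimes of Chru\'sciel--Delay \cite{CD}. In spherical symmetry, Dafermos \cite{Daf} deduced future completeness of $\scri^+$ from the presence of a trapped surface, for a large class of matter models. We know of no earlier result on Penrose's problem for general asymptotically simple spacetimes, even when $\Ric(g)=0$.

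The focusing of light cones with vertex on $\scri$ has been used for other purposes. It underlies the approach to the positivity of mass by Ashtekar--Penrose \cite{AP}, Penrose--Sorkin--Woolgar \cite{PSW}, and Chru\'sciel--Galloway \cite{CG}. Galloway \cite{Gal} used it to show that an asymptotically simple vacuum spacetime containing a null line is Minkowski space; see \cite{PW} for a recent development. We take from \cite{Gal} and from Chru\'sciel--Delay--Galloway--Howard \cite{CDGH} the method of treating nonsmooth horizons by support hypersurfaces and semiconvexity. Our area estimate uses the same mechanism as Hawking's area theorem \cite{HE,CDGH}. The cross sections have infinite area here, however, and the information we need is in the finite part.

\subsection{Horizons and the length of a generator}
\label{SsIH}

Part~\eqref{ItMainFut} of Theorem~\ref{ThmMain} is a consequence of a statement about a single generator, in which null geodesics are allowed to be trapped or incomplete. It refers to coordinates $(u,x,z)$ like those in \eqref{EqModel}, which we construct in Lemma~\ref{LemmaCoord}.

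\begin{thm}[Completeness criterion]
\label{ThmCrit}
Assume \eqref{EqNEC}, and let $\bar M$ be an asymptotically empty completion. Let $\gamma$ be a generator of $\scri^+$. Suppose that, for each $q\in\gamma$, the space $\bar M$ is strongly causal at $q$ and $J^-(q)\cap(M\cup\scri^+)$ is closed in $M\cup\scri^+$. Fix $p\in\gamma$.
\begin{enumerate}
\item\label{ItCritIff} The generator $\gamma$ is future complete if and only if $\cU\cap M\subset I^-(\gamma)$ for some neighborhood $\cU\subset\bar M$ of $p$.
\item\label{ItCritLen} In adapted coordinates centered at $p$, the set $I^-(\gamma)\cap\{u=0\}$ is given near $p$ by $x>h_\gamma(z)$, where $h_\gamma\geq 0$ is Lipschitz. If $U_*=\sup_\gamma u$ is finite, then
\begin{equation}
\label{EqLength}
  \frac{1}{\pi\rho^2}\int_{|z|<\rho}\Bigl(\frac{|z|^2}{2h_\gamma(z)}\Bigr)^2\dd z=U_*^2+\cO(\rho^2),\qquad\rho\searrow 0.
\end{equation}
\end{enumerate}
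\end{thm}

Thus a future incomplete generator always has an acceleration horizon $\pa I^-(\gamma)$, and near $\gamma$ this horizon has, on average, the shape it would have in Minkowski space. For a black hole spacetime satisfying the hypotheses, a generator is future complete as soon as its past is the whole exterior region $I^-(\scri^+)$.

For the proof, let $q=(U,0,0)\in\gamma$. Write the boundary of $J^-(q)\cap\{u=0\}$ as a graph $x=h_q(z)$, and compare it with \eqref{EqModel} by setting
\begin{equation}
\label{Eqw}
  w_q(z)=\log\frac{|z|^2}{2Uh_q(z)}.
\end{equation}
There are three steps.
\begin{enumerate}
\item The expansion of $\pa J^-(q)$ is nonnegative. Hence $w_q$ is subharmonic on a punctured disc, up to errors which only involve the geometry near $p$ (\S\ref{SsHSub}).
\item The null geodesics ending at $q$ are labeled by a Euclidean plane of impact parameters, and area does not increase from this plane to the graph. The part of the graph over $|z|>\eps$ comes from a region of area at most $4\pi U^2\eps^{-2}+o(1)$. It is essential that this expansion has no constant term (\S\ref{SsHArea}).
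\item The first step bounds the circular means of $e^{2w_q}$ from below. This lower bound accounts for all but a bounded part of the area allowed by the second step, and a uniform upper bound follows (\S\ref{SsHProof}).
\end{enumerate}

\begin{rmk}[Why the maximum principle is not enough]
\label{RmkMax}
For $0<\mu<1$, the functions $\mu\log(1+e^{1/\mu^2}|z|^2)$ are subharmonic and vanish at $0$, and their Laplacians have mass $4\pi\mu$. As $\mu\searrow 0$, they tend to $+\infty$ at every $z\neq 0$. The first step by itself does not prevent $w_q$ from behaving in this way while $U$ stays bounded. The area estimate does.
\end{rmk}

\subsection{Proper time and retarded time}
\label{SsIT}

Let $(M,g)$ be asymptotically simple. Fix a \emph{Bondi frame}, that is, coordinates $(u,\omega)$ on $\scri^+$ in which the space of generators is the unit round sphere and $u$ is a corresponding Bondi time. For $m\in M$, let $Z_m(\omega)$ be the earliest time at which a signal from $m$ reaches the generator $\omega$. This is the first arrival time of \cite{PSW}, whose graph is the earliest sheet of the light cone cut of Kozameh--Newman \cite{KN}. We write $d$ for the Lorentzian distance of $g$.

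\begin{thm}[Time delay inequality]
\label{ThmDelay}
Let $(M,g)$ be asymptotically simple, and assume \eqref{EqNEC}. For all $m\in M$ and $m'\in I^+(m)\cap M$,
\begin{equation}
\label{EqDelay}
  \frac{1}{4\pi}\int_{\Sph^2}\frac{\dd\omega}{(Z_{m'}(\omega)-Z_m(\omega))^2}\leq\frac{1}{d(m,m')^2}.
\end{equation}
\end{thm}

In Minkowski space, equality holds for all $m,m'$. By Jensen's inequality, \eqref{EqDelay} implies that the mean of $Z_{m'}-Z_m$ is at least $d(m,m')$: on average over directions, no clock appears to run fast when seen from infinity. The proof uses the area comparison for light cones of Choquet-Bruhat--Chru\'sciel--Mart\'in-Garc\'ia \cite{CCM} and Grant \cite{Gra}. For static spherically symmetric metrics, a link between this comparison and the redshift appears in \cite{BGS}. Sending $m$ to $\scri^-$ in \eqref{EqDelay} gives part~\eqref{ItMainPast} of Theorem~\ref{ThmMain}.

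\subsection{Outlook: the exceptional set}
\label{SsIO}

Theorem~\ref{ThmMain} shows that every generator has infinite length. If one asks that $u$ range over all of $\R$ on every generator, then one point remains open: we do not know whether a nonempty null set of generators of $\scri^+$ can be past incomplete. The proof of Theorem~\ref{ThmCrit} does not apply to this question, because the past of an early point of $\gamma$ does not come near $p$. The question concerns the end of $\scri^+$ at spatial infinity, which in an initial value problem is governed by the falloff of the data.

\subsection*{Outline of the paper}

We collect standard facts in \S\ref{SB}. In \S\ref{SG}, we construct coordinates along a generator and expand the nearby null geodesics. Theorem~\ref{ThmCrit} is proved in \S\ref{SH}. We turn to asymptotically simple spacetimes in \S\ref{SA}, where we prove Theorems~\ref{ThmMain} and~\ref{ThmDelay}.

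\section{Conformal and causal background}
\label{SB}

From now on, $(M,g)$ satisfies \eqref{EqNEC}, and $\bar M$ is an asymptotically empty completion. Causal sets, closures, and boundaries are taken in $\bar M$.

\subsection{Bondi time}
\label{SsBConf}

The Ricci tensors of $g$ and $\bar g=\Omega^2g$ are related by
\begin{equation}
\label{EqRic}
  \Ric(g)=\Ric(\bar g)+2\Omega^{-1}\bar\nabla^2\Omega+\bigl(\Omega^{-1}\bar\Box\Omega-3\Omega^{-2}|\dd\Omega|_{\bar g}^2\bigr)\bar g,
\end{equation}
where $\bar\Box=\tr_{\bar g}\bar\nabla^2$. Multiplying by $\Omega^2$ gives $|\dd\Omega|_{\bar g}^2=0$ on $\scri$. Thus $n=\bar\nabla\Omega$ is null and tangent to $\scri$. The generators are its maximal integral curves, and $\scri^+$ is the set where $n$ is future directed. Multiplying \eqref{EqRic} by $\Omega$ now shows that $\bar\nabla^2\Omega=\phi\bar g$ on $\scri$ for some function $\phi$.

If $\Omega$ is replaced by $\chi\Omega$ with $\chi>0$, then $n$ becomes $\chi^{-1}n$ and $\phi$ becomes $\chi^{-2}(\chi\phi+n\chi)$. By solving a linear ODE along the generators, with arbitrary positive data on a cross section, we can therefore arrange that
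\begin{equation}
\label{EqBondi}
  \bar\nabla^2\Omega=0\quad\text{on }\scri.
\end{equation}
The degenerate metric induced on $\scri$ is then invariant under the flow of $n$. A \emph{Bondi time} is a solution of $nu=1$. The remaining rescalings satisfy $n\chi=0$, so on each generator $u$ is unique up to increasing affine maps.

\subsection{Causality and focusing}
\label{SsBCaus}

Extend $(\bar M,\bar g)$ by a collar across $\scri$. Since $\scri$ is null, causal curves can cross it in one direction only. Consequently, a causal curve between points of $\bar M$ stays in $\bar M$, and a future directed causal curve in $\bar M$ which starts on $\scri^+$ stays on its generator. The usual results of causality theory \cite[Chapters~10 and~14]{ON} therefore apply in $\bar M$. In particular, if $m\in J^-(q)\setminus I^-(q)$, then any causal curve from $m$ to $q$ is an unbroken null geodesic, and no two of its points are conjugate except possibly the two endpoints. We call such a geodesic \emph{maximizing}. Strong causality at a point means that it has arbitrarily small \emph{causally convex} neighborhoods, i.e.\ neighborhoods containing every causal curve between two of their points.

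A null geodesic of $M$ with an endpoint on $\scri$ is transversal to $\scri$, as otherwise it would be a generator. Nearby null geodesics then also end on $\scri$, and the endpoint depends smoothly on the initial data. Affine parameters $s$ for $g$ and $t$ for $\bar g$ are related by $\dd t=\Omega^2\,\dd s$, so $|s|\to\infty$ at the endpoint.

Consider a two-parameter family of null geodesics issuing from one point of $\bar M$, with variation fields $J_1,J_2$ along a member $\sigma$. Its \emph{area density} in $M$ is
\[
  \cA=\bigl(\det g(J_i,J_j)\bigr)^{1/2}.
\]
The $J_i$ are orthogonal to $\sigma'$, so $\cA$ is unchanged if multiples of $\sigma'$ are added to them. Where $\cA>0$, Raychaudhuri's equation and \eqref{EqNEC} give
\begin{equation}
\label{EqRay}
  \frac{\dd^2}{\dd s^2}\sqrt\cA=-\frac12\bigl(|\text{shear}|^2+\Ric(g)(\sigma',\sigma')\bigr)\sqrt\cA\leq 0.
\end{equation}
For example, suppose that $\sigma$ is future directed and that no point of $\sigma([0,s))$ is conjugate to $\sigma(s)$. Then the null geodesics through $\sigma(s)$ which are close to $\sigma$ form a smooth null hypersurface near $\sigma(0)$, whose expansion $\theta=\cA'/\cA$ at $\sigma(0)$ obeys
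\begin{equation}
\label{EqCone}
  \theta\geq-2/s.
\end{equation}

\subsection{Semiconcave functions}
\label{SsBSemi}

Let $h$ be continuous on an open subset of $\R^2$. An \emph{upper support function} at $z_0$ is a smooth function $f\geq h$ near $z_0$ with $f(z_0)=h(z_0)$. If every $z_0$ admits one with $D^2f(z_0)\leq C$, then $h-\frac C2|z|^2$ is locally concave. In that case $h$ is locally Lipschitz and has a second order Taylor expansion almost everywhere. Its distributional Hessian is a measure whose singular part is nonpositive and whose density is the pointwise Hessian \cite[\S\S6.3--6.4]{EG}. If $h>0$, the same conclusions hold for $\log h$.

\section{Geometry near a generator}
\label{SG}

In this section and the next, $\gamma$ and $p$ are as in Theorem~\ref{ThmCrit}. By strong causality, $\gamma$ is not closed, so its compact segments are embedded.

\subsection{Adapted coordinates}
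\label{SsGC}

We use coordinates of Newman--Unti type \cite{NU} with flat cross sections. Capital indices take the values $1,2$.

\begin{lemma}[Adapted coordinates]
\label{LemmaCoord}
Near each compact segment of $\gamma$ containing $p$, there are coordinates $(u,x,z)$, whose germ at $p$ does not depend on the segment, with the following properties. The point $p$ is the origin, $x$ is a boundary defining function, $\gamma$ is given by $x=0$, $z=0$, and $u$ is a Bondi time on $\scri^+$. The metric $\bar g=x^2g$ satisfies $\bar\nabla^2x=0$ on $\scri^+$, and
\begin{equation}
\label{EqMetric}
\begin{gathered}
  \bar g=2\,\dd u\,\dd x+a\,\dd u^2+2b_A\,\dd u\,\dd z^A+k_{AB}\,\dd z^A\dd z^B,\\
  a=\cO(x^3),\qquad b_A=\cO(x^2),\qquad k_{AB}=\delta_{AB}+x\,c_{AB}(u,z)+\cO(x^2),
\end{gathered}
\end{equation}
where $\tr c=0$ and $c(0,0)=0$.
\end{lemma}

All coefficients are smooth, so these expansions may be differentiated. We note that $\det k=1+\cO(x^2)$ and
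\begin{equation}
\label{EqDual}
  \bar g^{-1}=2\,\pa_u\pa_x+\alpha\,\pa_x^2+2\beta^A\pa_x\pa_A+k^{AB}\pa_A\pa_B,
\end{equation}
with $\alpha=-a+k^{AB}b_Ab_B=\cO(x^3)$ and $\beta^A=-k^{AB}b_B=\cO(x^2)$. The field $\bar\nabla u=\pa_x$ is null and past directed. Thus $u$ is nondecreasing along future directed causal curves, with positive derivative unless the curve is tangent to $\pa_x$.

\begin{proof}[Proof of Lemma~\ref{LemmaCoord}]
\step{Coordinates on $\scri^+$.} Take a small disc $\Sigma\subset\scri^+$ through $p$ which is transversal to $n$. Using isothermal coordinates $z$ centered at $p$, choose $\Omega$ satisfying \eqref{EqBondi} so that the metric on $\Sigma$ is $|\dd z|^2$. Solve $nz=0$ and $nu=1$ with $u|_\Sigma=0$. Let $\ell$ be the null normal of $\Sigma$ at $p$ with $\bar g(\ell,n)=1$. If we replace $u$ by $u-\psi(z)$ for a quadratic form $\psi$, the second fundamental form of $\{u=0\}$ at $p$ along $\ell$ changes by $-D^2\psi$. We choose $\psi$ so that this second fundamental form vanishes.

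\step{Extension into $M$.} Keep $u$ and $z$ constant along the null geodesics which leave $\scri^+$ orthogonally to the level sets of $u$. The level sets of the extension are null. Hence $\bar\nabla u=\pa_t$ for a $\bar g$-affine parameter $t$ which vanishes on $\scri^+$. At $t=0$ we have $\pa_t\Omega=nu=1$, and $\pa_t^2\Omega=0$ by \eqref{EqBondi}. So $\Omega^{-2}-t^{-2}$ is smooth, and the equation $\pa_tr=-\Omega^{-2}$ has a solution for which $r-t^{-1}$ is smooth. Put $x=r^{-1}$. Then $x/\Omega=1$ on $\scri^+$, so $x$ also satisfies \eqref{EqBondi}, with the same $n=\pa_u$. From now on, let $\bar g=x^2g$. Then $\bar\nabla u=x^{-2}\Omega^2\pa_t=\pa_x$, which gives the first line of \eqref{EqMetric}.

On $\scri^+$, the identity $\bar\nabla x=\pa_u$ gives $a=b_A=0$. The $ux$ and $xA$ components of $\bar\nabla^2x=0$ give $\pa_xa=\pa_xb_A=0$ there. We are still free to add a function of $(u,z)$ to $r$. Since $r^2k=r^2\delta+rc+\cO(1)$, this changes $c$ by an arbitrary multiple of $\delta$, and we use it to achieve $\tr c=0$. The second fundamental form considered in the first step is pure trace after the conformal change, and it equals $\frac12c(0,0)$. Thus $c(0,0)=0$.

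\step{Vanishing of $a$ to third order.} Write $a=a_2x^2+\cO(x^3)$. Then $\alpha=-a_2x^2+\cO(x^3)$ and $\bar\Box x=-2a_2x+\cO(x^2)$. The trace of \eqref{EqRic} therefore reads
\[
  \tr_{\bar g}\Ric(g)=R_{\bar g}+6x^{-1}\bar\Box x-12x^{-2}\alpha=R_{\bar g}+\cO(x),
\]
so the scalar curvature $R_{\bar g}$ vanishes at $x=0$. There, $\bar g$ equals $\bar g_0=2\,\dd u\,\dd x+|\dd z|^2$, and its only nonzero first derivatives are $\pa_xk_{AB}$. A lower index $x$ can only be contracted with a lower index $u$, so the terms of $R_{\bar g}$ which are quadratic in first derivatives vanish. Raising indices with $\bar g_0$, we are left with
\[
  0=R_{\bar g}=\pa^\mu\pa^\nu\bar g_{\mu\nu}-\pa^\mu\pa_\mu\tr_{\bar g_0}\bar g=2a_2-2\pa_u\tr c=2a_2.\qedhere
\]
\end{proof}

\subsection{Light cones with vertex at infinity}
\label{SsGL}

Fix $q=(U,0,0)\in\gamma$ with $U>0$. For $y\in\R^2$, let $\sigma_y$ be the null geodesic of $\bar g$ which starts at $q$ with velocity
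\[
  \pa_x+y^A\pa_A-\tfrac12|y|^2\pa_u.
\]
These are all the past directed null geodesics from $q$ which enter $M$. In Minkowski space, $y$ is the impact parameter. We write $\cO_q$ for error terms whose constants may depend on $q$.

\begin{lemma}[Expansion for large impact parameter]
\label{LemmaGeod}
The area density $\cA$ of the family $(\sigma_y)$ tends to $1$ at $q$. If $|y|$ is large, $\sigma_y$ meets $\{u=0\}$ at a point $(0,x(y),z(y))$ near $p$. The points $z(y)$ cover a punctured neighborhood of $0$, and
\begin{equation}
\label{EqGeod}
  \frac{2Ux(y)}{|z(y)|^2}=1+\cO_q(|y|^{-2}),\qquad
  \frac{4U^2}{|z(y)|^2}=|y|^2+Q\Bigl(\frac{y}{|y|}\Bigr)+\cO_q(|y|^{-1}),
\end{equation}
where $Q$ is a trace-free quadratic form depending on $q$.
\end{lemma}

\begin{proof}
For small $t$, we have $x=t+\cO(t^2)$ along $\sigma_y$, and $\pa_{y^A}\sigma_y=t(\pa_A-y_A\pa_u)+\cO(t^2)$. Since $g=x^{-2}\bar g$, it follows that $\cA\to 1$.

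Extend the coefficients of \eqref{EqDual} smoothly to $x<0$. Null geodesics are the projections of the zero energy orbits of
\[
  H=\xi_u\xi_x+\tfrac12\alpha\xi_x^2+\beta^A\xi_A\xi_x+\tfrac12k^{AB}\xi_A\xi_B.
\]
Put $\eta=2y/|y|^2$. Up to parameterization, $\sigma_y$ corresponds to the covector $\dd x-\eta_A\dd z^A-\frac12|\eta|^2\dd u$ at $q$. For $\eta=0$, the orbit is $\gamma$, with $\xi=\dd x$. Since $\dot u=\xi_x$, for small $\eta$ we may use $u\in[0,U]$ as the parameter, and the orbit depends smoothly on $\eta$. In particular, $x$, $z$, $\xi_A$, and $\xi_x-1$ are $\cO_q(|\eta|)$.

From $H=0$ we get $\xi_u=\cO_q(|\eta|^2)$. Then $\dot x=\xi_u+\alpha\xi_x+\beta^A\xi_A$ gives $x=\cO_q(|\eta|^2)$. Write $c_u=c(u,0)$. Using $k^{AB}=\delta_{AB}-xc_{AB}+\cO(x^2)$, we find
\[
  \dot\xi_A=-\pa_AH=\cO_q(|\eta|^4),\qquad
  \dot\xi_x=-\pa_xH=\tfrac12c_u(\eta,\eta)+\cO_q(|\eta|^3).
\]
Hence $\xi_A=-\eta_A+\cO_q(|\eta|^4)$ and $\xi_x=1+Q_u(\eta)+\cO_q(|\eta|^3)$, where the quadratic form $Q_u=-\frac12\int_u^Uc_s\,\dd s$ is trace-free. The equations for $x$ and $z$ now become
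\begin{align*}
  \frac{\dd x}{\dd u}&=-\tfrac12|\eta|^2+\cO_q(|\eta|^4),\\
  \frac{\dd z}{\dd u}&=-\eta+Q_u(\eta)\eta+\tfrac12(U-u)|\eta|^2c_u\eta+\cO_q(|\eta|^4).
\end{align*}
The first shows that $x>0$ for $0\leq u<U$, and that $x=\frac12U|\eta|^2+\cO_q(|\eta|^4)$ at $u=0$. The second shows that $\eta\mapsto z|_{u=0}$ is a local diffeomorphism at $0$, and that at $u=0$
\[
  |z|^2=U^2|\eta|^2\Bigl(1-\frac1U\int_0^U\bigl(2Q_u(\eta)+(U-u)c_u(\eta,\eta)\bigr)\dd u+\cO_q(|\eta|^3)\Bigr).
\]
The integral is a trace-free quadratic form in $\eta$. Since $|\eta|=2/|y|$, this proves \eqref{EqGeod}.
\end{proof}

\section{The past of a point at infinity}
\label{SH}

\subsection{Height functions}
\label{SsHH}

Fix a causally convex open neighborhood $\cW$ of $p$ with compact closure in the coordinate patch. We take it so small that it misses some point $q_1=(U_1,0,0)\in\gamma$ with $U_1>0$; it then misses all later points of $\gamma$ too. Choose $x_0,R\in(0,1)$ so that
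\[
  \cC=\{u=0,\ 0\leq x\leq x_0,\ |z|\leq R\}\subset\cW.
\]
The point $(0,x_0,0)$ is joined to $q_1$ by a causal curve with a corner at $p$, so it lies in $I^-(q_1)$. After decreasing $R$, the same holds for all points $(0,x_0,z)\in\cC$.

For the rest of this section, $q=(U,0,0)\in\gamma$ with $U\geq U_1$. \emph{Constants $C$, and constants in $\cO(\cdot)$ without subscript, are independent of $q$.} Define
\[
  h_q(z)=\min\{x\in[0,x_0]\colon(0,x,z)\in J^-(q)\},\qquad|z|\leq R.
\]

\begin{lemma}[Basic properties]
\label{LemmaBasic}
The functions $h_q$ have the following properties.
\begin{enumerate}
\item\label{ItBasic1} $h_q$ is continuous, $0<h_q(z)<x_0$ for $z\neq 0$, and $\cC\cap I^-(q)=\{x>h_q(z)\}$.
\item\label{ItBasic2} Each point $(0,h_q(z),z)$ with $z\neq 0$ is joined to $q$ by a maximizing segment of some $\sigma_y$. Each $\sigma_y$ meets $\cC$ at most once, and does so transversally.
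\item\label{ItBasic3} $h_q$ is nonincreasing in $U$, and $h_q\leq C|z|^2$. The function $w_q$ in \eqref{Eqw} satisfies $\liminf_{z\to 0}w_q(z)\geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(0,0,z)\in J^-(q)$, this point lies on $\gamma$. The segment of $\gamma$ joining it to $p$ lies in $\cW$, so $z=0$. Thus $h_q(z)>0$ for $z\neq 0$. Since $I^-(q)$ is open, we have $h_q<x_0$, and the graph of $h_q$ is disjoint from $I^-(q)$.

The future directed null geodesics tangent to $-\pa_x$ in $\cC$ end on $\scri^+\cap\cW$, hence not at $q$. A causal curve which follows one of them down to the graph and then continues to $q$ is therefore not an unbroken null geodesic. So all points above the graph lie in $I^-(q)$. This makes $h_q$ upper semicontinuous, and it is lower semicontinuous because $J^-(q)$ is closed. We have proved \eqref{ItBasic1}, and also the first claim of \eqref{ItBasic2}.

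No $\sigma_y$ is tangent to $\pa_x$ at a point of $\cC$, so each intersection with $\cC$ is transversal. Between two intersections, $\sigma_y$ would stay in $\cW$, where $u$ is monotone along it. This contradicts transversality, and \eqref{ItBasic2} follows.

Monotonicity in $U$ is clear. We have $h_q(z(y))\leq x(y)$, so the first formula in \eqref{EqGeod} gives the claim about $w_q$. Applied to $q_1$, it gives $h_q\leq h_{q_1}\leq C|z|^2$.
\end{proof}

We now drop the subscript $q$ from $h_q$ and $w_q$. Let $0<|z_0|<R$, and let $\sigma$ be a future directed maximizing null geodesic from $m=(0,h(z_0),z_0)$ to $q$. Normalize its tangent $N$ at $m$ by $\dd u(N)=1$, and write
\[
  \bar g(N,\cdot)=\dd x-\zeta_A\,\dd z^A+\mu\,\dd u.
\]
The null condition determines $\mu$, and \eqref{EqDual} gives
\begin{equation}
\label{EqN}
  N=\pa_u+\tfrac12\bigl(\alpha-k^{AB}\zeta_A\zeta_B\bigr)\pa_x+\bigl(\beta^A-k^{AB}\zeta_B\bigr)\pa_A.
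\end{equation}
By \S\ref{SsBCaus}, the past light cone of any interior point of $\sigma$ has a smooth sheet through $m$ with normal $N$. This sheet lies in $J^-(q)$. It therefore meets $\{u=0\}$ in the graph $x=f(z)$ of an upper support function for $h$ at $z_0$, and $\dd f(z_0)=\zeta$.

\begin{lemma}[Uniform gradient bound]
\label{LemmaGrad}
After decreasing $R$, independently of $q$, we have $|\zeta|^2\leq Ch(z_0)$. Moreover, $h-C|z|^2$ is locally concave on $0<|z|<R$, and $|\dd h|^2\leq Ch$ almost everywhere.
\end{lemma}

\begin{proof}
Parameterize $\sigma$ by the $\bar g$-affine parameter $t$ for which $\sigma(0)=m$ and $\dot\sigma(0)=N/|N|$, where $|\cdot|$ is the Euclidean norm of the coordinates. Since $\cC$ is compact and $q\notin\cW$, there is a uniform $t_0>0$ so that $\sigma([0,t_0])\subset\cW\cap M$ and $|\dot\sigma|\leq 2$ on $[0,t_0]$. The Hessian of $x$ vanishes on $\scri^+$, so along this segment
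\[
  x>0,\qquad\ddot x=\bar\nabla^2x(\dot\sigma,\dot\sigma)\leq K^2x
\]
for a uniform $K>0$. Thus $0<x(t_0)\leq x(0)\cosh(Kt_0)+\dot x(0)K^{-1}\sinh(Kt_0)$, which gives $-\dot x(0)\leq Cx(0)$. In view of \eqref{EqN}, this means that
\[
  |\zeta|^2\leq Ch(z_0)(1+|\zeta|^2).
\]
Since $h\leq CR^2$, the first claim follows once $R$ is small.

In particular, $\zeta$ is bounded, so $\sigma$ is uniformly transversal to $\{u=0\}$. We may assume that $t_0$ is smaller than a uniform injectivity radius of the extended metric. The support function $f$ defined by the light cone of $\sigma(t_0)$ then has a Hessian at $z_0$ which depends continuously on $(m,\zeta)$ in a fixed compact set. So $D^2f(z_0)\leq C$, and \S\ref{SsBSemi} applies. At points where $h$ is differentiable, $\dd h=\zeta$.
\end{proof}

The radius $R$ is fixed from now on.

\subsection{Approximate subharmonicity}
\label{SsHSub}

\begin{prop}[Differential inequality]
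\label{PropSub}
There is a vector field $V$ on $0<|z|<R$, with $|V|\leq C|z|^2$, so that in the sense of distributions
\begin{equation}
\label{EqSub}
  \Delta w\geq\operatorname{div}V-C|z|,\qquad\Delta=\pa_1^2+\pa_2^2.
\end{equation}
\end{prop}

\begin{proof}
\step{Expansion of a support hypersurface.} Let $f$ be one of the support functions above. Its graph has tangent vectors $e_A=\pa_A+(\pa_Af)\pa_x$, and $\bar g(e_A,e_B)=k_{AB}$. The expansion along $N$ at $m$ with respect to $\bar g$ is therefore
\[
  \bar\theta=-k^{AB}\bar g(N,\bar\nabla_{e_A}e_B)=-k^{AB}\pa_A\pa_Bf-P,\qquad
  P=k^{AB}N^\lambda\Gamma_{\lambda\mu\nu}e_A^\mu e_B^\nu,
\]
where $\Gamma_{\lambda\mu\nu}=\bar g(\pa_\lambda,\bar\nabla_\mu\pa_\nu)$.

We estimate $P$, writing $z$ for $z_0$. At $m$ we have $x=h\leq C|z|^2$ and $\zeta=\cO(\sqrt h)$. Hence $N^u=1$, $N^A=\cO(\sqrt h)$, and $N^x=\cO(h)$. All first derivatives of the coefficients of $\bar g$ are $\cO(h)$, except for $\pa_xk_{AB}$, which is $\cO(|z|)$ because $c(0,0)=0$. The terms of $P$ with $\lambda=x$ are thus $\cO(h|z|)$. The terms with $\lambda=D\in\{1,2\}$ are $\cO(\sqrt h)\,\cO(h+\sqrt h\,|z|)$, since $\Gamma_{DAB}=\cO(h)$. For $\lambda=u$, we use
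\begin{gather*}
  \Gamma_{uxx}=0,\qquad\Gamma_{uxA}=\tfrac12\pa_xb_A=\cO(h),\\
  k^{AB}\Gamma_{uAB}=k^{AB}\pa_Ab_B-\tfrac12\pa_u\log\det k=\cO(h^2).
\end{gather*}
Altogether, $P=\cO(h|z|)$. The expansion with respect to $g=x^{-2}\bar g$ is $\theta=\bar\theta-2N^x/x$. By \eqref{EqN}, we obtain
\begin{equation}
\label{EqTheta}
  \theta/h=-k^{AB}\pa_A\pa_B\log f+\cO(|z|),
\end{equation}
with an error term which does not depend on the choice of $f$.

\step{Passage to $h$.} Give $\sigma$ the $g$-affine parameter $s\in[0,\infty)$ with initial velocity $N$. For the support function coming from the cone of $\sigma(s)$, we have $\theta\geq-2/s$ by \eqref{EqCone}. Wherever $h$ has a second order expansion, $D^2\log h\leq D^2\log f$. Letting $s\to\infty$ in \eqref{EqTheta}, we conclude that almost everywhere
\begin{equation}
\label{EqLogh}
  -k^{AB}(0,h(z),z)\,\pa_A\pa_B\log h\geq-C|z|.
\end{equation}
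The singular part of $D^2\log h$ is nonpositive, so \eqref{EqLogh} holds as an inequality of measures.

On the graph, write $k^{AB}=\delta^{AB}+hB^{AB}$. Here $B$ is a smooth function of $(h,z)$ which vanishes at the origin. Thus $|B|\leq C|z|$, and $|\pa(hB)|\leq C(|z|\sqrt h+h)$ by Lemma~\ref{LemmaGrad}. The product rule gives
\[
  hB^{AB}\pa_A\pa_B\log h=\pa_A(B^{AB}\pa_Bh)-\pa_A(hB^{AB})\frac{\pa_Bh}{h},
\]
and the last term is $\cO(|z|)$. Since $\Delta w=-\Delta\log h$ for $z\neq 0$, we obtain \eqref{EqSub} with $V^A=B^{AB}\pa_Bh$.
\end{proof}

\subsection{Renormalized area}
\label{SsHArea}

Denote by $S(\rho)$ the mean of $e^{2w}$ over the circle $|z|=\rho$.

\begin{prop}[Area estimate]
\label{PropArea}
We have
\begin{equation}
\label{EqArea}
  \limsup_{\eps\searrow 0}\int_\eps^R\bigl(S(\rho)-1\bigr)\frac{\dd\rho}{\rho^3}\leq C.
\end{equation}
\end{prop}

\begin{proof}
The set of $y$ for which $\sigma_y$ meets the relative interior of $\cC$ is open. By Lemma~\ref{LemmaBasic}\eqref{ItBasic2}, the intersection point $F(y)=(0,x(y),z(y))$ is unique and smooth in $y$. For large $|y|$, it is the point described in Lemma~\ref{LemmaGeod}. The derivatives of $F$ differ from the variation fields of $(\sigma_y)$ by multiples of $\sigma_y'$. Since $g$ restricts to $x^{-2}k_{AB}\dd z^A\dd z^B$ on $\cC\cap M$, the area density at $F(y)$ is
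\[
  \cA=x^{-2}\sqrt{\det k}\;|\det D_yz|.
\]

Let $E$ be the set of $y$ for which $F(y)$ lies on the graph of $h$ and $\eps<|z(y)|<R$. For $y\in E$, the segment of $\sigma_y$ from $F(y)$ to $q$ is maximizing, so $\cA>0$ in its interior. By \eqref{EqRay} and Lemma~\ref{LemmaGeod}, $\sqrt\cA$ is a concave function of $s\in[0,\infty)$ with limit $1$. It is therefore nondecreasing, and $\cA\leq 1$ at $F(y)$. The map $y\mapsto z(y)$ sends $E$ onto the annulus, so the area formula gives
\begin{equation}
\label{EqAreaE}
  \int_{\eps<|z|<R}h^{-2}\sqrt{\det k}\;\dd z\leq\int_E\cA\,\dd y\leq|E|.
\end{equation}

Put $Y=2U/\eps$, and let $\eps$ be small depending on $q$. Every $y\in E\setminus\{0\}$ satisfies
\[
  |y|^2\leq Y^2-Q(y/|y|)+\cO_q(\eps).
\]
This is trivial for $|y|\leq Y/2$, and otherwise it follows from \eqref{EqGeod} and $|z(y)|>\eps$. Now $Q$ has mean zero on the unit circle. Integration in polar coordinates therefore gives $|E|\leq\pi Y^2+\cO_q(\eps)$.

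On the other side of \eqref{EqAreaE}, we have $\det k=1+\cO(h^2)$ on the graph, and so
\[
  h^{-2}\sqrt{\det k}\geq h^{-2}-C=4U^2e^{2w}|z|^{-4}-C.
\]
Dividing by $4U^2\geq 4U_1^2$, we arrive at
\[
  2\pi\int_\eps^RS(\rho)\frac{\dd\rho}{\rho^3}\leq\frac{\pi}{\eps^2}+C+\cO_q(\eps).
\]
Subtracting $2\pi\int_\eps^R\rho^{-3}\dd\rho=\pi\eps^{-2}-\pi R^{-2}$ proves \eqref{EqArea}.
\end{proof}

\subsection{Proof of the completeness criterion}
\label{SsHProof}

\begin{prop}[Uniform comparison with Minkowski space]
\label{PropUnif}
For $0<\rho\leq R$,
\begin{equation}
\label{EqUnif}
  \Bigl|\frac{1}{\pi\rho^2}\int_{|z|<\rho}e^{2w}\,\dd z-1\Bigr|\leq C\rho^2,\qquad\int_{|z|<R}|w|\,\dd z\leq C.
\end{equation}
\end{prop}

\begin{proof}
Let $W(\rho)$ be the mean of $w$ over $|z|=\rho$; it is locally Lipschitz on $(0,R)$. Let $v(\rho)=\cO(\rho^2)$ be the mean of the radial component of $V$. Testing \eqref{EqSub} against radial functions shows that
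\[
  \Psi(\rho)=\rho W'(\rho)-\rho v(\rho)+C\rho^3
\]
agrees almost everywhere with a nondecreasing function. If this function were negative somewhere, then $\rho W'$ would be bounded above by a negative constant near $0$, and $W$ would tend to $+\infty$ as $\rho\searrow 0$. Since $S\geq e^{2W}$ by Jensen's inequality, this contradicts \eqref{EqArea}.

Hence $\Psi\geq 0$, and so $W'\geq-C\rho^2$. We also know that $\liminf_{\rho\searrow 0}W\geq 0$, by Lemma~\ref{LemmaBasic}\eqref{ItBasic3}. Therefore
\[
  W(\rho)\geq-C\rho^3,\qquad S(\rho)\geq 1-C\rho^3.
\]
The negative part of the integrand in \eqref{EqArea} is thus uniformly bounded. It follows that $\int_0^R|S-1|\rho^{-3}\,\dd\rho\leq C$, which implies the first estimate in \eqref{EqUnif}. The second follows from the first, the lower bound for $W$, and the elementary inequality $|w|\leq e^{2w}-2w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmCrit}]
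Let $U\nearrow U_*\in(0,\infty]$. The functions $h_q$ are uniformly Lipschitz by Lemma~\ref{LemmaGrad}, and they decrease to a Lipschitz function $h_\gamma\geq 0$. By Lemma~\ref{LemmaBasic}\eqref{ItBasic1},
\[
  \cC\cap I^-(\gamma)=\{x>h_\gamma(z)\}.
\]

\step{The incomplete case.} Suppose that $U_*<\infty$. Multiply the first estimate in \eqref{EqUnif} by $U^2$ and use monotone convergence. This gives \eqref{EqLength}. In particular, $h_\gamma>0$ almost everywhere. The points $(0,x,z)$ with $0<x<h_\gamma(z)$ then lie in $M\setminus I^-(\gamma)$ and accumulate at $p$.

\step{The complete case.} Suppose that $U_*=\infty$. Then $w_q\to-\infty$ on the open set $\{h_\gamma>0\}$. By the second estimate in \eqref{EqUnif} and Fatou's lemma, this set is empty. So the cross section $\cC\cap\scri^+$ lies in the closure of $I^-(\gamma)$.

Apply this conclusion at a point $p'\in\gamma$ later than $p$. We obtain a cross section $\Sigma'\ni p'$ in the closure of $I^-(\gamma)$, and hence $I^-(\Sigma')\subset I^-(\gamma)$. From any $m\in M$ close to $p$, we can follow $-\pa_x$ to $\scri^+$ and then a generator to $\Sigma'$. This causal curve has a corner, so $m\in I^-(\Sigma')\subset I^-(\gamma)$.
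\end{proof}

\section{Applications to asymptotically simple spacetimes}
\label{SA}

Let $(M,g)$ be asymptotically simple. We use the following structure theorem \cite[\S6.9]{HE}, \cite{New}: $M$ is globally hyperbolic with noncompact Cauchy surfaces, and each of $\scri^\pm$ is diffeomorphic to $\R\times\Sph^2$, with the lines $\R\times\{\omega\}$ as generators. The falloff of the Ricci tensor enters this result only through the fact that $\scri$ is null.

\subsection{Future completeness}
\label{SsAF}

We verify the hypotheses of Theorem~\ref{ThmCrit}. Facts of this kind are classical, cf.\ \cite[\S6.9]{HE} and \cite{New}, and we include proofs for completeness. For $m\in M$, let $\Lambda(m)$ be the union of the future directed null geodesics from $m$, including their endpoints. It is compact by \S\ref{SsBCaus}.

\begin{lemma}[Causal structure]
\label{LemmaCausal}
Let $m\in M$, let $\gamma$ be a generator of $\scri^+$, and let $q\in\gamma$.
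\begin{enumerate}
\item\label{ItCausal1} We have $\pa I^+(m)\subset\Lambda(m)$. In particular, $J^+(m)$ is closed.
\item\label{ItCausal2} All sufficiently late points of $\gamma$ lie in $I^+(m)$, and all sufficiently early points lie outside $J^+(m)$.
\item\label{ItCausal3} The set $J^-(q)\cap(M\cup\scri^+)$ is closed in $M\cup\scri^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Part \eqref{ItCausal1}.} Global hyperbolicity gives $M\cap\pa I^+(m)\subset\Lambda(m)$. Each point of $\scri\setminus\Lambda(m)$ thus has a neighborhood whose intersection with $M$ is either contained in $I^+(m)$ or disjoint from it. For a point of $\scri^+$, both alternatives imply that it is not in $\pa I^+(m)$. On the connected set $\scri^-$, which misses $\Lambda(m)$, the same alternative holds everywhere. It must be the second, as one sees from chronology at the endpoint of a past directed null geodesic from $m$.

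\step{Part \eqref{ItCausal2}.} The set $\scri^+\cap\pa I^+(m)$ is compact. So each end of $\scri^+\cong\R\times\Sph^2$ has a neighborhood which lies either in $I^+(m)$ or outside $J^+(m)$. The set $I^+(m)\cap\scri^+$ is nonempty and is preserved under motion to the future along generators. It therefore contains the future end. If it contained the past end, it would be all of $\scri^+$. Then $\pa I^+(m)$ would be a nonempty compact achronal boundary in $M$. Such a set projects homeomorphically onto a Cauchy surface along a timelike vector field, contrary to noncompactness.

\step{Part \eqref{ItCausal3}, points of $M$.} Let $m\in M\cap\overline{J^-(q)}$. Choose $m_j\in I^-(m)\cap M$ converging monotonically to $m$ along a timelike curve. Then $q\in I^+(m_j)$. By \eqref{ItCausal1} and \eqref{ItCausal2}, $\gamma$ has a first point $q_j$ in $J^+(m_j)$, and $q_j\in\Lambda(m_j)$. The $q_j$ increase along $\gamma$ and precede $q$. Their limit lies in $\Lambda(m)$ by the continuous dependence of endpoints. So $m\in J^-(q)$.

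\step{Part \eqref{ItCausal3}, points of $\gamma$.} Suppose that $q'\in\gamma$ is later than $q$ and lies in $\overline{J^-(q)}$. From any point of $I^-(q)\subset I^-(q')$, there are then causal curves to $q$ passing arbitrarily close to $q'$. This violates strong causality at $q$. In particular, $M\not\subset I^-(q)$.

\step{Part \eqref{ItCausal3}, other points of $\scri^+$.} Let $p'$ lie on a generator $\gamma'\neq\gamma$. We first show that $p'$ is not a limit of points $m_j\in M\cap\pa I^-(q)$. Otherwise, by the case of points of $M$, there are null geodesics $\sigma_j$ from $m_j$ to $q$. We may assume that their directions converge at both ends. The limiting direction at $p'$ is not transversal to $\scri^+$, since $\sigma_j$ would then end near $p'$. Neither is the one at $q$: if it were, the $\sigma_j$, prolonged to $\scri^-$, would converge uniformly to a null geodesic meeting $\scri^+$ only at $q$. So the limiting directions are those of $\gamma'$ and $\gamma$.

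Fix $m\in M$. By \eqref{ItCausal2}, we can choose $p''\in\gamma'\cap I^+(m)$ later than $p'$, and $q''\in\gamma\setminus J^+(m)$ earlier than $q$. For large $j$, the geodesic $\sigma_j$ begins close to the segment $[p',p'']$ and ends close to the segment $[q'',q]$. These segments are disjoint, so $\sigma_j$ passes near $p''$ before it passes near $q''$. Hence $q''\in\overline{I^+(m)}=J^+(m)$, a contradiction.

Each point of the connected set $\scri^+\setminus\gamma$ therefore has a neighborhood whose intersection with $M$ is either contained in $I^-(q)$ or disjoint from it, and the same alternative holds everywhere. By \eqref{ItCausal2}, the first would give $M\subset I^-(q)$, which we have excluded. So $\scri^+\setminus\gamma$ misses $\overline{I^-(q)}=\overline{J^-(q)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}\eqref{ItMainFut}]
By Lemma~\ref{LemmaCausal}\eqref{ItCausal3}, Theorem~\ref{ThmCrit} applies to every generator $\gamma$ of $\scri^+$. Lemma~\ref{LemmaCausal}\eqref{ItCausal2} gives $M\subset I^-(\gamma)$, so $\gamma$ is future complete. The claim about $\scri^-$ follows by reversing time.
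\end{proof}

\subsection{The time delay inequality and past completeness}
\label{SsAP}

By uniformization and \S\ref{SsBConf}, we can choose $\Omega$ so that \eqref{EqBondi} holds on $\scri^+$ and the space of generators is the unit round sphere. This gives a Bondi frame $(u,\omega)$ with $n=\pa_u$. By Lemma~\ref{LemmaCausal}, each generator has a first point $(Z_m(\omega),\omega)$ in $J^+(m)$, and this point is the endpoint of a maximizing null geodesic from $m$.

\begin{proof}[Proof of Theorem~\ref{ThmDelay}]
Let $m_\tau$, $\tau\in[0,T]$, be a smooth timelike curve from $m$ to $m'$, parameterized by proper time. It suffices to prove \eqref{EqDelay} with $T$ in place of $d(m,m')$. Use an orthonormal frame to identify the unit vectors $v\perp\dot m_\tau$ with $\Sph^2$. Let $\sigma_{\tau,v}(s)$ be the $g$-geodesic from $m_\tau$ with initial velocity $\dot m_\tau+v$. Its endpoint $(\hat u,\hat\omega)\in\scri^+$ is a smooth function of $(\tau,v)$. The field $\Omega^{-2}\sigma_{\tau,v}'$ is a $\bar g$-affine tangent. Let $L$ be its value at the endpoint, and put
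\[
  \kappa(\tau,v)=-\bar g(L,n)=-\dd\Omega(L)>0.
\]
From $\dd t=\Omega^2\dd s$, we see that $s\Omega\to\kappa^{-1}$ as $s\to\infty$.

\step{Solid angles.} Let $E_\tau$ be the compact set of $v$ for which $\sigma_{\tau,v}$ is maximizing up to its endpoint. Then $\hat\omega(\tau,\cdot)$ maps $E_\tau$ onto $\Sph^2$. For fixed $\tau$, the area density of the family $\sigma_{\tau,v}$ satisfies $\cA\sim s^2$ as $s\searrow 0$, and $\Omega^2\cA\to|\det D_v\hat\omega|$ as $s\to\infty$. If $v\in E_\tau$, then \eqref{EqRay} gives $\cA\leq s^2$ for all $s$. Hence
\begin{equation}
\label{EqSolid}
  |\det D_v\hat\omega|\leq\kappa^{-2}\quad\text{on }E_\tau.
\end{equation}

\step{Arrival times.} Write
\[
  Z(\tau,\omega)=Z_{m_\tau}(\omega)=\min\{\hat u(\tau,v)\colon\hat\omega(\tau,v)=\omega\}.
\]
This function is lower semicontinuous, and it is increasing in $\tau$. By the theorems of Lebesgue, Sard, and Fubini, for almost every $(\tau,\omega)$ the derivative $\pa_\tau Z$ exists and $\omega$ is a regular value of $\hat\omega(\tau,\cdot)$. Fix such a pair with $0<\tau<T$, and any $v\in E_\tau$ with $\hat\omega(\tau,v)=\omega$. The implicit function theorem gives a smooth curve $v(\tau')$ through $v$ with $\hat\omega(\tau',v(\tau'))=\omega$.

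In a variation through null geodesics, the inner product of the variation field with the affine tangent is constant along each geodesic. For our variation and the metric $\bar g$, it equals $g(\dot m_\tau,\dot m_\tau+v)=-1$ at the initial point, and $-\kappa\,\dd\hat u/\dd\tau'$ at the endpoint. Now $Z(\tau',\omega)\leq\hat u(\tau',v(\tau'))$, with equality at $\tau'=\tau$. The derivatives at $\tau$ must therefore agree, and
\[
  \pa_\tau Z(\tau,\omega)=\kappa(\tau,v)^{-1}.
\]

\step{Integration.} For almost every $\tau$, the area formula and \eqref{EqSolid} give
\[
  \int_{\Sph^2}(\pa_\tau Z)^{-2}\,\dd\omega\leq\int_{E_\tau}\kappa^2|\det D_v\hat\omega|\,\dd v\leq 4\pi.
\]
By monotonicity and Jensen's inequality, for almost every $\omega$,
\[
  (Z_{m'}-Z_m)^{-2}\leq\Bigl(\int_0^T\pa_\tau Z\,\dd\tau\Bigr)^{-2}\leq T^{-3}\int_0^T(\pa_\tau Z)^{-2}\,\dd\tau.
\]
The integral of the right hand side over $\Sph^2$ is at most $4\pi T^{-2}$.
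\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}\eqref{ItMainPast}]
Let $u_-(\omega)\in[-\infty,\infty)$ be the infimum of $u$ on the generator $\omega$ of $\scri^+$. This function is upper semicontinuous, so $\{u_-=-\infty\}$ is a $G_\delta$ set.

Fix $m'\in M$. A past directed null geodesic from a point of $I^-(m')\cap M$ ends in $I^-(m')\cap\scri^-$. So there is a smooth $\bar g$-timelike curve from $\scri^-$ to $m'$. Its $g$-length is infinite, because $\Omega$ vanishes to first order at its initial point. Thus $d(m,m')\to\infty$ as $m$ tends to $\scri^-$ along this curve. Since $0<Z_{m'}-Z_m<Z_{m'}-u_-$, Theorem~\ref{ThmDelay} yields
\[
  \int_{\Sph^2}(Z_{m'}-u_-)^{-2}\,\dd\omega=0.
\]
Hence $u_-=-\infty$ almost everywhere. Together with part~\eqref{ItMainFut}, this proves the claim for $\scri^+$, and time reversal gives it for $\scri^-$.
\end{proof}

\end{document}
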